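# One-pass step-size control is instance optimal for nonlinear parabolic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A classical step-size controller marches forward in time, tests each trial step with a local indicator, and never revisits an accepted step. We prove that such a controller can be instance optimal. Its error is at most a constant times the best approximation error with a fixed fraction of its number of steps, rejected steps included. The result covers discontinuous Galerkin time stepping of every order for Lipschitz parabolic problems, Lipschitz ODEs and the two-dimensional Navier–Stokes equations. It also covers the implicit Euler method for the p-Laplace, p-Stokes and porous medium equations. For monotone problems it holds for every weak solution, without step restrictions, and with constants independent of the final time and of the spatial discretization.

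## 1. Introduction

Does step-size control based only on the current step converge at the best possible rate? Feischl and Niederkofler [FN] observe that the convergence rates of the classical controllers are "not well understood to this day", and that such controllers may even fail to reach the final time.

### Previous results

For **one-pass** methods:

- Kreuzer, Möller, Schmidt and Siebert [KMSS] and Gaspoz, Kreuzer, Siebert and Ziegler [GKSZ] treat linear parabolic equations. Their algorithms reach the final time within a given tolerance. Optimality is not proved.
- Kacewicz [Ka] proves near-minimal cost for smooth ODEs. This result is asymptotic and concerns the maximal local error.

Optimality for the global error is known for **multi-pass** methods, which repeatedly solve the whole problem and refine the time mesh:

- Moon, Szepessy, Tempone and Zouraris [MSTZ] prove asymptotic optimality for smooth ODEs.
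- Feischl [F] proves rate optimality for the heat equation under a CFL condition. Rate optimality for Lipschitz ODEs is proved in [FN, FNN].
- Feischl, Henríquez and Niederkofler [FHN] remove the CFL condition for linear self-adjoint problems with $f\in H^1(0,T;V')$. They use Radau IIA schemes with at least two stages and explain why their approach misses implicit Euler.
- Feischl, Gräßle and Niederkofler [FGN] obtain instance optimality of an estimator for the heat equation, by repeated refinement and coarsening in space and time. They give a proof outline and a partial Lean certificate.

### What is new

We prove non-asymptotic instance optimality **in one pass**, for the error itself and without a data oscillation term. To our knowledge these are also the first optimality results for adaptive time stepping, with any number of passes, that cover nonlinear parabolic PDEs uniformly in the spatial discretization.

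We do not adapt the spatial mesh, so we do not recover the spatial part of [FGN]. Our indicator is of residual type, and we make no claim about embedded Runge–Kutta estimators. Time integrals and implicit equations are assumed to be evaluated exactly.

### Method

The starting point is the idea of Berselli and Růžička [BR]. They subtract time averages of the equation directly from the scheme, with no intermediate problem, and estimate the difference in the natural distance by changes of shift. They obtain a priori rates for regular solutions on uniform time grids.

We use this comparison on a single interval, and let the equation take the place of their regularity assumption. This gives an estimate in which each step may be charged *either* its best approximation error *or* its indicator. Optimality then follows by counting.

## 2. Setting and results

### 2.1 Hypotheses

Let $V\subset H\subset V'$ be a real Gelfand triple, with $V$ separable and reflexive. The norm and inner product of $H$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Fix $1<p<\infty$ and put
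$$\mathcal W(I)=\{w\in L^p(I;V): w'\in L^{p'}(I;V')\}.$$
This space embeds into $C(\bar I;H)$, and integration by parts holds in it. Let $u\in\mathcal W(0,T)$ solve
$$u'=F(t,u),\qquad u(0)=u_0\in H .$$

We measure an increment $w\in V$ at a base point $z\in V$ by a number $N_z(w)\ge0$. The simplest choice is $N_z(w)=\frac12\|w\|_V^2$. In general, $N$ is continuous on $V\times V$, convex and even in $w$, and satisfies:

- **(N1)** $N_z(\lambda w)\le\max(\lambda^{r_1},\lambda^{r_2})N_z(w)$ for $\lambda\ge0$, where $1<r_1\le r_2$.
- **(N2)** $N_z(w)\le L\,(N_v(w)+N_v(z-v))$.
- **(N3)** $c_0^{-1}\|w\|_V^p-c_0\le N_0(w)\le c_0(1+\|w\|_V^p)$ for some $c_0>0$.

Let $N_z^*(g)=\sup_{w\in V}\{\langle g,w\rangle-N_z(w)\}$. With $\alpha>0$, $\omega\ge0$ and $u=u(t)$, we assume:

- **(F1)** $\langle F(t,u)-F(t,v),u-v\rangle\le-\alpha N_u(u-v)+\omega\|u-v\|^2$.
- **(F2)** $N_u^*(F(t,u)-F(t,v))\le L\,N_u(u-v)$.
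- **(F3)** $\omega\|w\|^2\le L\,N_z(w)$ for all $w,z\in V$. This is void in the monotone case $\omega=0$.

Finally we fix a polynomial degree $k\geq 0$ and assume:

- **(K)** Either $k=0$, or $N_z$ does not depend on $z$.

The constants $c,C$, and those hidden in $\lesssim$ and $\simeq$, depend only on $k,r_1,r_2,\alpha,L$. Section 6 verifies the hypotheses for the equations in the abstract.

### 2.2 Steps, errors and indicator

Let $I=(a,b)$ and $\tau=b-a$. A *step* on $I$ from $y\in H$ is any $U\in\mathbb P_k(I;V)$ with $F(\cdot,U)\in L^{p'}(I;V')$ and
$$\int_I(U',\varphi)+(U(a)-y,\varphi(a))=\int_I\langle F(t,U),\varphi\rangle\qquad\forall\varphi\in\mathbb P_k(I;V).\tag{1}$$
This is the dG($k$) method. For $k=0$ it is implicit Euler with time-averaged data.

Throughout, steps satisfy $\omega\tau\le\gamma$, with $\gamma>0$ from Proposition 7. This is no restriction if $\omega=0$. We assume that such steps exist, but not that they are unique.

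A *chain* is a sequence of steps on consecutive intervals. The first starts from $u_0$ at time $0$, and each later one starts from the preceding end value. We need (F1) and (F2) only for $v=U(t)$, where $U$ belongs to a chain.

Let $\Pi$ be the $L^2(I)$-projection onto $\mathbb P_k$. The jump of a step is $j=U(a)-y$, and its discrete derivative is $G=\Pi F(\cdot,U)$. For $k=0$ we have $G=(U-y)/\tau$. Write
$$[w]=\int_I N_{u(t)}(w(t))\,dt,\qquad [g]^*=\int_I N^*_{u(t)}(g(t))\,dt .$$
The same integrals with a fixed base point $z$ are denoted $[w]_z$ and $[g]_z^*$. Vectors are regarded as constant functions. Define
$$\operatorname{err}(I)=[u-U]+[u'-G]^*,$$
$$E(I)=\inf_{v\in\mathbb P_k(I;V)}[u-v]+\inf_{g\in\mathbb P_k(I;V')}[u'-g]^*,$$
$$\eta(I)=\min_{w\in V}\Big\{\tfrac12\|j-w\|^2+\tau N_{U(b)}(w)\Big\}+[F(\cdot,U)-G]^*_{U(b)}.\tag{2}$$
These are the error, the best approximation error and the indicator. All three are squared quantities. For $N_z=\frac12\|\cdot\|_V^2$, the error is that of $u$ in $L^2(V)$ plus that of $u'$ in $L^2(V')$. The indicator depends only on the step.

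Clearly $E(I)\le\operatorname{err}(I)$. Restricting polynomials to subintervals gives
$$\sum_iE(I_i)\le E(J)\qquad\text{for disjoint } I_i\subset J.\tag{3}$$
For a partition $\mathcal P$, let $E(\mathcal P)$ and $\eta(\mathcal P)$ be the sums over its intervals. For a chain on $\mathcal P$ with nodes $t_m$, put
$$\operatorname{Err}(\mathcal P)=\max_m\|u(t_m)-U(t_m^-)\|^2+\sum_{I\in\mathcal P}\operatorname{err}(I).$$

### 2.3 Results

**Theorem 1 (hybrid estimate).** With $C_*=Ce^{C\omega T}$, every chain satisfies
$$\operatorname{Err}(\mathcal P)+\eta(\mathcal P)\le C_*\sum_{I\in\mathcal P}\min\{E(I),\eta(I)\}.$$
In particular, $\operatorname{Err}$, $E$ and $\eta$ are equivalent on arbitrary partitions.

**Theorem 2 (equidistribution is instance optimal).** Let $\mu,\sigma>0$. Suppose a chain of $M$ steps covers $(0,T)$, with $\eta(I)\le\mu$ for every step and $\eta(\mathcal P)\ge\sigma\mu M$. Then
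$$\operatorname{Err}(\mathcal P)\le C_*\inf\{E(\mathcal Q):\ \mathcal Q\text{ any partition of }(0,T),\ \#\mathcal Q\le1+\sigma M/C_*\}.$$
Moreover, no chain has more than $C_*E((0,T))/(\sigma\mu)$ steps with $\eta(I)\ge\sigma\mu$.

Thus any controller that keeps $\eta$ in a band $[\sigma\mu,\mu]$ is instance optimal, and its steps cannot accumulate before $T$. This does not count the trials needed to find the steps. The following controller also has optimal total cost.

**Algorithm.** Fix $\mu>0$ and a partition $\mathcal T_0$ of $(0,T)$ whose intervals satisfy $\omega|I|\le\gamma$. If $\omega=0$, one may take $\mathcal T_0=\{(0,T)\}$. Start with $y=u_0$, credit $\beta=0$, and the intervals of $\mathcal T_0$ pending. While some interval is pending:

1. Remove the leftmost pending interval $J$ and set $\beta\leftarrow\beta+\mu$. Compute a trial step on $J$ from $y$.
2. If $\eta(J)>\beta$, *reject* it and make the two halves of $J$ pending.
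3. Otherwise *accept* it and replace $y$ by its end value. If $J$ is a left half, set $\beta\leftarrow\beta-\eta(J)$. If not, reset $\beta\leftarrow0$.

This is step halving in which each trial earns $\mu$ units of tolerance. The credit plays the role of the modified errors in the tree algorithms of Binev and DeVore [BD].

Let $\mathbb T$ be the set of partitions obtained from $\mathcal T_0$ by bisections, with no grading condition. Put $n(\mathcal Q)=\#\mathcal Q-\#\mathcal T_0$.

**Theorem 3 (optimal error and cost).** The algorithm terminates. Its output $\mathcal P$ uses $\#\mathcal T_0+2n(\mathcal P)$ trials in total. With $C_1=CC_*\geq 1$,
$$\operatorname{Err}(\mathcal P)+\mu\,n(\mathcal P)\le C_1\inf_{\mathcal Q\in\mathbb T}\{E(\mathcal Q)+\mu\,n(\mathcal Q)\}.\tag{4}$$
In particular,
$$\operatorname{Err}(\mathcal P)\le C_1E(\mathcal Q)\quad\text{for all }\mathcal Q\in\mathbb T\text{ with }n(\mathcal Q)\le n(\mathcal P)/C_1 .$$

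The last statement is instance optimality in the sense of [DKS]. It implies that every algebraic rate attainable in $\mathbb T$ is attained by the algorithm.

**Theorem 4 (the plain test loses at most a logarithm).** Replace the rejection test by $\eta(J)>\mu$. The algorithm still terminates. Estimate (4) holds with $n(\mathcal P)$ replaced by $n(\mathcal P)/\Lambda$, where $\Lambda\ge1$ bounds the bisection depth of $\mathcal P$. Without this replacement, (4) holds with no uniform constant.

## 3. Time averages in the natural distance

Substituting a multiple of $w$ in the definition of $N_z^*$ shows that $N_z^*$ satisfies (N1) with the conjugate exponents. By convexity, both $N_z$ and $N_z^*$ are therefore subadditive up to a constant. From $|\langle g,w\rangle|\le N_z(\lambda w)+N_z^*(g/\lambda)$ we obtain Young's inequalities
$$|\langle g,w\rangle|\le\varepsilon N_z(w)+C_\varepsilon N_z^*(g),\qquad|\langle g,w\rangle|\le C_\varepsilon N_z(w)+\varepsilon N_z^*(g).$$

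By (N2), $N_z(z-v)\simeq N_v(z-v)$ and $N_z(w)\ge L^{-1}N_v(w)-N_z(z-v)$. Taking conjugates gives
$$N_z^*(g)\lesssim N_v^*(g)+N_v(z-v).$$
With $v=0$, this estimate, (N2) and (N3) show that $[u]+[u']^*$ is finite on $(0,T)$. Hence $E(I)$ is finite and tends to $0$ as $|I|\to0$.

For $v\in\mathbb P_k(I;V)$ and $z=v(b)$ we have the *change of base*
$$[w]\lesssim[w]_z+[u-v],\qquad[w]_z\lesssim[w]+[u-v],\tag{5}$$
and the same with $[g]^*$, $[g]_z^*$ in place of $[w]$, $[w]_z$. Indeed, by (K), either the base is irrelevant or $v\equiv z$.

Put $E_0=\inf_{v\in\mathbb P_k(I;V)}[u-v]$. Then $E_0\le E(I)$, and $E_0\le[u-U]$ for every step $U$ on $I$.

An *averaging operator* is a map $Kw(t)=\tau^{-1}\int_I\kappa(t,s)w(s)\,ds$ with a scalar kernel satisfying $|\kappa|\le C$.

**Lemma 5.**

(a) For an averaging operator $K$ and $t_0\in\bar I$,
$$[Kw]+[(Kw)(t_0)]\lesssim[w]+E_0,\qquad[Kg]^*\lesssim[g]^*+E_0 .$$

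(b) For $w\in\mathcal W(I)$ with mean value $\bar w$,
$$\sup_I\|w-\bar w\|^2\lesssim[w]+[w']^*+E_0 .$$

*Proof.* By (5), it suffices to prove the estimates for a fixed base $z$ and without $E_0$. Jensen's inequality gives $\tau N_z(Kw(t))\lesssim[w]_z$ for every $t$, and likewise for $N_z^*$. This proves (a).

For (b), let $w_0=w-\bar w$. Then $w_0(t)=\int_I\chi(t,s)w'(s)\,ds$ with $\chi(t,s)=(s-a)/\tau-1_{\{s>t\}}$, and $|\chi|\le1$. Pairing with $w_0(t)$ gives, for almost every $t$,
$$\|w_0(t)\|^2\le[w']_z^*+\tau N_z(w_0(t)).$$
Hence
$$\sup_I\|w_0\|^2\le\frac1\tau\int_I\|w_0\|^2+2\int_I|\langle w',w_0\rangle|\le3\big([w']_z^*+[w_0]_z\big).$$
Finally, $[w_0]_z\lesssim[w]_z$ by Jensen's inequality. ∎

The usual dG interpolant [T] uses the value $u(b)$, which need not lie in $V$. We replace that value by a weighted average. Let $\Pi^+$ be the $L^2(I)$-projection onto $\mathbb P_{k+1}$, and define $\pi w\in\mathbb P_k$ by
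$$(\pi w)(b)=(\Pi^+w)(b),\qquad w-\pi w\perp\mathbb P_{k-1}\quad(\mathbb P_{-1}=\{0\}).$$
By scaling, $\Pi$, $\Pi^+$ and $\pi$ are averaging operators. Each reproduces $\mathbb P_k$.

**Lemma 6.** $\ [u-\pi u]+[u'-\Pi u']^*+\sup_I\|u-\Pi^+u\|^2\lesssim E(I)$.

*Proof.* Let $v\in\mathbb P_k(I;V)$ and $g\in\mathbb P_k(I;V')$. Since $u-\pi u=(1-\pi)(u-v)$ and $u'-\Pi u'=(1-\Pi)(u'-g)$, Lemma 5(a) bounds the first two terms.

The function $u-\Pi^+u=(1-\Pi^+)(u-v)$ has mean zero. The map $Kg=(\Pi^+\int_a^{\,\cdot} g)'$ is an averaging operator that reproduces $\mathbb P_k$, so $(u-\Pi^+u)'=(1-K)(u'-g)$. Apply Lemma 5(b) and then 5(a), and take the infimum over $v$ and $g$. ∎

## 4. The one-step estimate

For $x\in H$ define
$$D_I(x)=\inf_{\xi\in V}\{\|x-\xi\|^2+[\xi]\}.$$
The next result shows that an incoming error $x$ affects the indicator only through $D_I(x)$, and that the step dissipates a comparable amount.

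**Proposition 7.** There is $\gamma\in(0,1]$, depending only on $k,r_1,r_2,\alpha,L$, with the following property. Let $U$ be a step of a chain, on $I=(a,b)$ from $y$, with $\omega\tau\le\gamma$. Put $e_a=u(a)-y$ and $e_b=u(b)-U(b)$. Then
$$\|e_b\|^2+c\big(\operatorname{err}(I)+\eta(I)+D_I(e_a)\big)\le(1+C\omega\tau)\|e_a\|^2+C\min\{E(I),\eta(I)\},\tag{A}$$
$$\operatorname{err}(I)+\eta(I)\lesssim E(I)+D_I(e_a).\tag{B}$$

*Proof.* We omit the argument $I$ and write
$$e=u-U,\quad R=F(\cdot,u)-F(\cdot,U),\quad o=F(\cdot,U)-G,\quad z=U(b),$$
$$X=[e],\qquad Y=\|e_a-(\pi e)(a)\|^2 .$$
Note that $e(a)=e_a-j$ and $E_0\le X$. By (F1), (F2) and (5),
$$\int_I\langle R,e\rangle\le-\alpha X+\omega\int_I\|e\|^2,\qquad[R]^*+[R]_z^*+[e]_z\lesssim X.\tag{6}$$

**Step 1: a priori bound.** We claim that for every $\xi\in V$,
$$\|e_b-\xi\|^2+Y+\alpha X\le(1+C\omega\tau)\|e_a-\xi\|^2+C(E+[\xi]).\tag{7}$$
Split $e=\theta+\zeta$, where $\theta=\pi e-\xi$ and $\zeta=u-\pi u+\xi$. Put $x=e_a-\xi$ and $\rho=(u-\Pi^+u)(b)$. Then $e_b-\xi=\theta(b)+\rho$, and Lemma 6 gives
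$$[\zeta]+\|\rho\|^2\lesssim E+[\xi].$$

Test the equation for $u$ with $\varphi\in\mathbb P_k(I;V)$, subtract (1), and integrate by parts. Since $u-\pi u\perp\varphi'$, we obtain
$$(\theta(b)+\rho,\varphi(b))-(x,\varphi(a))-\int_I(\theta,\varphi')=\int_I\langle R,\varphi\rangle.\tag{8}$$
For $k=0$ this is the averaged error equation used in [BR]. The choice $\varphi=\theta$ gives
$$\|e_b-\xi\|^2+Y=\|x\|^2+\|\rho\|^2+2\int_I\langle R,e-\zeta\rangle .$$
By (6), Young's inequality and (F3),
$$\|e_b-\xi\|^2+Y+\tfrac32\alpha X\le\|x\|^2+C(E+[\xi])+4\omega\tau\sup_I\|\theta\|^2.\tag{9}$$

It remains to bound $\theta$. The form $\mathcal B(q,\varphi)=q(b)\varphi(b)-\int_Iq\varphi'$ on scalar polynomials of degree at most $k$ is nondegenerate. Indeed, $\mathcal B(q,\cdot)=0$ forces $q(b)=0$ and $q\perp\mathbb P_{k-1}$, and Legendre polynomials do not vanish at $b$.

So for each $t_0\in\bar I$ there is a polynomial $\varphi_0$ with $\mathcal B(q,\varphi_0)=q(t_0)$ for all $q$. Scaling gives $|\varphi_0|\le C$, and $q=1$ gives $\varphi_0(a)=1$. Thus (8) implies
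$$\theta(t_0)=x-\varphi_0(b)\rho+\int_I\varphi_0R\qquad\text{in }V'.\tag{10}$$
Pair this with $\theta(t_0)$. Lemma 5(a) gives $[\theta(t_0)]\lesssim X+[\xi]$, so
$$\|\theta(t_0)\|^2\lesssim\|x\|^2+\|\rho\|^2+[R]^*+[\theta(t_0)]\lesssim\|x\|^2+X+E+[\xi].$$
Inserting this in (9) proves (7), provided $\gamma$ is small.

**Step 2: a posteriori bound.** We claim that
$$\|e_b\|^2+\alpha X\le(1+C\omega\tau)\|e_a\|^2+C\eta.\tag{11}$$
The minimum in (2) is attained at some $w$, since the functional is convex, continuous and coercive. Put $h=j-w$. Then $h/\tau$ is a subgradient of $N_z$ at $w$, so
$$N_z^*(h/\tau)=(h/\tau,w)-N_z(w)\le N_z(2w).$$
Consequently,
$$\|h\|^2+[w]_z+[h/\tau]_z^*+[o]_z^*\lesssim\eta.\tag{12}$$

Let $\ell\in\mathbb P_k$ satisfy $\tau^{-1}\int_I\ell q=q(a)$ for all $q\in\mathbb P_k$. Then $|\ell|\le C$, the mean of $\ell$ is $1$, and (1) reads $G=U'+\ell j/\tau$. Set
$$\psi(t)=\frac1\tau\int_t^b\ell,\qquad\hat e=e+\psi w .$$
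This is the dG reconstruction of [MN], applied only to the part $w$ of the jump. We have
$$\hat e(a)=e_a-h,\qquad\hat e(b)=e_b,\qquad\hat e'=R+o+\ell h/\tau .$$
Integrating the derivative of $\|\hat e\|^2$ gives
$$\|e_b\|^2=\|e_a\|^2-\|h\|^2+2\int_I\langle R+o,e+\psi w\rangle+\frac2\tau\int_I\ell\,(h,\hat e-\hat e(a)).\tag{13}$$

By Lemma 5(b), (5), (6) and (12),
$$\sup_I\|\hat e-\hat e(a)\|^2\lesssim X+\eta .$$
So the last term of (13) is at most $\varepsilon X+C_\varepsilon\eta$. Young's inequalities *with base $z$*, together with (6) and (12), give the same bound for the integrals of $\langle R,\psi w\rangle$, $\langle o,e\rangle$ and $\langle o,\psi w\rangle$.

For $\int_I\langle R,e\rangle$ we use (6) and the following consequence of (F3):
$$\omega\int_I\|e\|^2\le2L[\psi w]_z+2\omega\tau\sup_I\|\hat e\|^2\lesssim\eta+\omega\tau(\|e_a\|^2+X).$$
Taking $\varepsilon$ and $\gamma$ small proves (11).

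**Step 3: the remaining quantities.** The identities
$$u'-G=R+o=(u'-\Pi u')+\Pi R,$$
together with (5), (6) and Lemmas 5 and 6, give
$$E\le\operatorname{err}\lesssim X+\eta,\qquad\operatorname{err}+[o]_z^*\lesssim X+E.\tag{14}$$

In the minimum in (2), use the competitor $w_0=(\pi e-\Pi^+e)(a)$. It satisfies $[w_0]_z\lesssim X$ and
$$j-w_0=\big(e_a-(\pi e)(a)\big)-(u-\Pi^+u)(a).$$
By Lemma 6 and (14), $\eta\lesssim X+Y+E$. The competitor $\xi=(\pi e)(a)$ gives $D_I(e_a)\lesssim X+Y$. Using $E\lesssim X+\eta$ once more, we conclude that
$$\operatorname{err}+\eta+D_I(e_a)\lesssim X+Y+\min\{E,\eta\}.\tag{15}$$

**Step 4: conclusion.** Taking the infimum over $\xi$ in (7) gives $X+Y\lesssim E+D_I(e_a)$. With (15), this proves (B).

If $E\le\eta$, then (A) follows from (15) and (7) with $\xi=0$. Otherwise, add $\lambda$ times (7) with $\xi=0$ to $1-\lambda$ times (11), and use $E\lesssim X+\eta$. This gives
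$$\|e_b\|^2+\lambda Y+(\alpha-C\lambda)X\le(1+C\omega\tau)\|e_a\|^2+C\eta .$$
Fix $\lambda>0$ small and apply (15) to obtain (A). ∎

## 5. Proofs of the theorems

### Theorem 1

Write $D(I)$ for the quantity $D_I(e_a)$ of the step on $I$. Iterate (A), using that the initial error is zero and that $\prod_I(1+C\omega|I|)\le e^{C\omega T}$. We obtain the slightly stronger estimate
$$\operatorname{Err}(\mathcal P)+\sum_{I\in\mathcal P}\big(\eta(I)+D(I)\big)\le C_*\sum_{I\in\mathcal P}\min\{E(I),\eta(I)\}.\tag{16}$$
∎

### Theorem 2

At most $\#\mathcal Q-1$ steps contain a node of $\mathcal Q$ in their interior. For these we bound the minimum in (16) by $\mu$. Every other step lies in an interval of $\mathcal Q$, and for those we use $E(I)$ and (3). Thus
$$\operatorname{Err}(\mathcal P)+\sigma\mu M\le C_*\big(E(\mathcal Q)+\mu(\#\mathcal Q-1)\big),$$
which proves the first claim. The second follows from $\eta(\mathcal P)\le C_*E((0,T))$. ∎

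### Theorem 3

**Rejected steps.** Suppose $J$ is rejected and its left half $I$ is accepted. Both trials have the same incoming error $e_a$. We claim that
$$\eta(J)\lesssim E(J)+D(I).\tag{17}$$
By (B), it suffices to show $D_J(e_a)\lesssim D_I(e_a)+E(J)$. If $N_z$ is independent of $z$, then $D_J\le2D_I$. If $k=0$, two changes of base give, for all $\xi,v\in V$,
$$\int_JN_u(\xi)\lesssim|I|N_v(\xi)+\int_JN_u(u-v)\lesssim\int_IN_u(\xi)+\int_JN_u(u-v).$$
Taking infima proves (17).

**Rounds.** Divide the run into *rounds*, each ending with a reset of $\beta$. A round begins with a right half or an interval of $\mathcal T_0$.

The rejected intervals of a round form a sequence $J_1\supset J_2\supset\cdots$, in which each is a half of the preceding one. If $J_{i+1}$ is a right half, its left sibling was accepted just before. A completed round either is a single accepted trial, or ends with both halves of its last rejected interval $J_m$ accepted. In the second case we call $J_m$ *terminal*. Terminal intervals of different rounds are disjoint.

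Fix $\mathcal Q\in\mathbb T$ and put $S=E(\mathcal Q)+\mu\,n(\mathcal Q)$. Call an interval of the bisection forest *coarse* if it strictly contains an interval of $\mathcal Q$. Otherwise it is contained in an interval of $\mathcal Q$, and we call it *fine*. There are exactly $n(\mathcal Q)$ coarse intervals, and their ancestors are coarse.

We first consider the run up to the end of an arbitrary completed round.

**The error.** Suppose a round accepts some coarse interval, and let $I$ be the last one. Let $i\ge0$ be the number of rejections before $I$ in that round. Then $I,J_1,\dots,J_i$ are $i+1$ coarse intervals tried in the round.

Up to and including $I$, the round has made at most $2i+1$ trials. By the acceptance rule, the indicators it has accepted so far sum to at most $(2i+1)\mu$. No interval is tried twice, so
$$\sum_{I\text{ accepted and coarse}}\eta(I)\le2\mu\,n(\mathcal Q).$$
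By (3), the values $E(I)$ of the accepted fine intervals sum to at most $E(\mathcal Q)$. Hence (16) gives
$$\operatorname{Err}+\sum_{I\text{ accepted}}\big(\eta(I)+D(I)\big)\le2C_*S.\tag{18}$$

**The number of rejections.** At the $m$-th rejection of a round,
$$m\mu<\eta(J_m)+\sum_{I\text{ accepted earlier in the round}}\eta(I).\tag{19}$$
If the terminal interval of a round is coarse, then all its rejected intervals are coarse. Such rounds contain at most $n(\mathcal Q)$ rejections in total.

For the rounds whose terminal interval is fine, apply (19) and (17) to that interval. These intervals are disjoint, so their values of $E$ sum to at most $E(\mathcal Q)$. With (18) we obtain
$$\mu\cdot\#\{\text{rejections}\}\le\mu\,n(\mathcal Q)+CE(\mathcal Q)+C\sum_{I\text{ accepted}}\big(\eta(I)+D(I)\big)\le CC_*S.\tag{20}$$

**Termination.** With $\mathcal Q=\mathcal T_0$, estimate (20) bounds the number of rejections in completed rounds at every stage of the run.

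Consider a rejected interval $J_m$ in an unfinished round. The previously accepted steps, followed by the trial on $J_m$, form a chain. By (19), Theorem 1 and (3), $m\mu\le C_*E(\mathcal T_0)$. So there are finitely many rejections, and the algorithm terminates.

The final number of rejections is $n(\mathcal P)$, and each creates two trials. Estimates (18) and (20) give (4). ∎

### Theorem 4

Define the rounds as before. Accepted steps satisfy $\eta(I)\le\mu$, so (18) still holds. Every terminal interval has $\eta>\mu$. By (17), (3) and (18), there are therefore at most $CC_*S/\mu$ terminal intervals.

Rounds without rejections only shorten the pending list. So a nonterminating run would end in an infinite round $J_1\supset J_2\supset\cdots$, with $E(J_i)\to0$. There are two cases.

- Infinitely many $J_i$ have an accepted left half $I_i$. Then $\sum_iD(I_i)<\infty$ by (16), and (17) gives $\eta(J_i)\to0$ along these indices.
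- All but finitely many $J_i$ have the same left endpoint and the same incoming error $x$. Since $V$ is dense in $H$, we have $D_{J_i}(x)\to0$. Then (B) gives $\eta(J_i)\to0$.

Both cases contradict $\eta(J_i)>\mu$, so the run terminates. Each round has at most $\Lambda$ rejections, which proves the stated bound.

For the last claim, take $u'=-\lambda u$ on $(0,1)$, with $k=0$, $N_z(w)=\lambda w^2/2$ and $\mathcal T_0=\{(0,1)\}$. The constants $r_1,r_2,\alpha,L$ do not depend on $\lambda$, and $E(\mathcal T_0)\le u_0^2/2$. A first step of length $\tau\ge1/\lambda$ has
$$\eta=\frac{u_0^2}{2}\Big(\frac{\lambda\tau}{1+\lambda\tau}\Big)^3\ge\frac{u_0^2}{16}.$$
For $u_0^2=17\mu$ this forces $n(\mathcal P)\ge\log_2\lambda$, while the right side of (4) is at most $9C_1\mu$. ∎

**Remark (prescribed global tolerance).** Given $\mathrm{TOL}>0$, run the algorithm of Theorem 3 with $\mu=2^{-i}\mathrm{TOL}$ for $i=0,1,\dots$, and abandon run $i$ if it needs more than $2^i$ trials. The first completed run has $\eta(\mathcal P)\le\mathrm{TOL}$, hence $\operatorname{Err}(\mathcal P)\le C_*\mathrm{TOL}$.

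If $\mathcal Q\in\mathbb T$ satisfies $E(\mathcal Q)\le\mathrm{TOL}/(4C_1)$, then by (4) run $i$ needs at most $2^{i-1}+2C_1\#\mathcal Q$ trials. All runs together therefore use at most $16C_1\#\mathcal Q$ trials.

## 6. Applications

### 6.1 Lipschitz problems, every order

Let $V$ be a Hilbert space, $p=2$ and $N_z(w)=\frac12\|w\|_V^2$. Let $F$ be measurable in $t$ and uniformly Lipschitz from $V$ to $V'$, with $F(\cdot,0)\in L^2(0,T;V')$. Assume the Gårding inequality (F1) for all pairs of arguments. Then (N1)–(N3), (F1)–(F3) and (K) hold for every $k$.

This includes nonsymmetric linear problems with time-dependent coefficients, strongly monotone quasilinear diffusion with Lipschitz reaction terms, and globally Lipschitz ODEs.

Steps exist for the following reason. For $Z\in\mathbb P_k(I;H)$, the Browder–Minty theorem solves (1) with right side $F(t,U)-\omega U+\omega Z$. For the differences $\delta U,\delta Z$ of two such pairs, testing with $\delta U$ and arguing as in (10) gives
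$$\|\delta U\|_{L^2(I;H)}^2\lesssim\omega\tau\,\|\delta Z\|_{L^2(I;H)}\|\delta U\|_{L^2(I;H)}.$$
So $Z\mapsto U$ is a contraction, after decreasing $\gamma$ if necessary.

If $\mathcal J:V\to V'$ is the Riesz map, the indicator is
$$\eta(I)=\tfrac12\big(j,\;j-(1+\tau\mathcal J)^{-1}j\big)+\tfrac12\|(1-\Pi)F(\cdot,U)\|^2_{L^2(I;V')}.$$
The resolvent resembles the filter used in stiff Radau codes [HW, §IV.8].

### 6.2 Degenerate and singular equations, implicit Euler

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain, $p>\max\{1,2d/(d+2)\}$ and $\delta\ge0$. Put
$$\mathbf S(P)=(\delta+|P|)^{p-2}P,\qquad\phi_a(t)=\int_0^t(\delta+a+s)^{p-2}s\,ds .$$
We use the following inequalities from [DE, DK], collected in [BR, §2.2]. Their constants do not depend on $\delta$:
$$(\mathbf S(P)-\mathbf S(Q))\cdot(P-Q)\simeq\phi_{|P|}(|P-Q|),\qquad|\mathbf S(P)-\mathbf S(Q)|\simeq\phi'_{|P|}(|P-Q|),$$
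$$\phi_{|Q|}(t)\lesssim\phi_{|P|}(t)+\phi_{|P|}(|P-Q|).$$

For $f\in L^{p'}(0,T;V')$ let $F(t,v)=f(t)-Av$, where
$$\langle Av,w\rangle=\int_\Omega\mathbf S(\mathcal Dv)\cdot\mathcal Dw,\qquad N_z(w)=\int_\Omega\phi_{|\mathcal Dz|}(|\mathcal Dw|).$$

| Equation | $V$ | $H$ | $\mathcal D$ |
|---|---|---|---|
| p-Laplace | $W_0^{1,p}$ | $L^2$ | gradient |
| p-Stokes, no-slip | solenoidal $W_0^{1,p}$ | $L^2$-closure of $V$ | symmetric gradient |
| porous medium, fast diffusion | $L^p$ | $H^{-1}$ | identity |

The three displayed inequalities give, in order, (F1) with $\omega=0$, (F2) and (N2). For (F2) one also uses $\phi_a^*(\phi_a'(t))\le\phi_a(2t)$. Substitution in the integral defining $\phi_a$ gives (N1) with exponents $\min(p,2)$ and $\max(p,2)$. Condition (N3) follows from the Poincaré and Korn inequalities. The solution $u$ and the steps exist by monotone operator theory.

Hence Theorems 1–4 hold for $k=0$ and all $u_0\in H$. The constants are independent of $\delta$, $T$ and the data, and $[u-U]$ is equivalent to the squared natural distance of [BR].

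Here the second term of (2) is a data oscillation, which vanishes if $f$ does not depend on time. The first term can be evaluated by one more Euler step. With $\bar f$ the mean of $f$ on $I$, solve $\tilde U+\tau A\tilde U=U+\tau\bar f$ and put $w=\tilde U-U$. Then $j-w=\tau(A\tilde U-AU)$, so
$$Z:=\|j\|^2-\|w\|^2=\|j-w\|^2+2(j-w,w)\simeq\|j-w\|^2+\tau N_U(w).$$
For every $\xi\in V$, Young's inequality gives
$$Z\le2(j-w,j-\xi)+2\tau\langle A\tilde U-AU,\xi\rangle\le\tfrac12Z+C\big(\|j-\xi\|^2+\tau N_U(\xi)\big).$$
The first term of (2) is therefore equivalent to $\|U-y\|^2-\|\tilde U-U\|^2$. Since (A) and (B) persist for any equivalent indicator, this expression may be used in Theorems 1–3.

**Spatial discretization.** In §§6.1–6.2, replacing $V$ by a finite-dimensional subspace can only decrease $N_z^*$. The hypotheses thus hold with the same constants, with $u$ the semidiscrete solution. No CFL condition and no stability of an $L^2$-projection is needed.

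### 6.3 Two-dimensional Navier–Stokes equations, every order

Let $V\subset H$ be the usual solenoidal spaces on a bounded Lipschitz domain in $\mathbb R^2$, with no-slip conditions. Take $N_z(w)=\frac12\|\nabla w\|^2$ and
$$\langle F(t,v),w\rangle=\langle f(t),w\rangle-\nu(\nabla v,\nabla w)+(v\otimes v,\nabla w),\qquad f\in L^2(0,T;V').$$
Assume $u\in L^\infty(0,T;L^4)$, as holds for strong solutions. Steps exist by the usual Galerkin and compactness argument.

For $e=u-v$, Ladyzhenskaya's inequality bounds the convective contribution to (F1) by $C\|u\|_{L^4}\|e\|^{1/2}\|\nabla e\|^{3/2}$. This gives (F1), and (F3) follows from the Poincaré inequality. Moreover,
$$\|u\otimes u-v\otimes v\|\le2\|u\|_{L^4}\|e\|_{L^4}+\|e\|_{L^4}^2\le C(\|u\|_{L^4}+\|e\|)\|\nabla e\| .$$
So (F2) holds once all steps of all chains are uniformly bounded in $H$.

To see this bound, test (1) with $U$ and sum along the chain. This bounds $\|y\|$ and $\|U\|_{L^2(I;V)}$ in terms of the data. Let $m=\sup_I\|U\|$. Then $\|F(\cdot,U)\|_{L^2(I;V')}\le C(1+m)$. As in (10),
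$$U(t_0)=y+\int_I\varphi_0F(\cdot,U).$$
Pair this with $U(t_0)$ and use $\tau\|U(t_0)\|_V^2\le C\|U\|_{L^2(I;V)}^2$. We obtain $m^2\le C(1+m)$, as required.

Theorems 1–4 therefore hold for every $k$ and for large data. The constants depend on $k$, $\nu$, $\Omega$, $T$, the norms of the data, and $\|u\|_{L^\infty(L^4)}$.
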